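\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fT}{\mathfrak T}
\newcommand{\ft}{\mathfrak t}
\newcommand{\At}{\mathrm{At}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Mf}{\mathcal M\mathrm f}
\newcommand{\hilbp}{\mathcal H\mathrm{ilb}^n_{p(t)}}

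\begin{document}

\title[Rigid curves in $\PP^4$]{Rigid curves on the Hilbert schemes of $\PP^4$ and of every larger projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A smooth non-degenerate curve $X\subset\PP^n$ is \emph{rigid} if its orbit under $\PGL_{n+1}$ is open in the Hilbert scheme. For $n\le 3$ only rational normal curves are rigid. We prove that for every $n\geq4$, and in particular in $\PP^4$, there are curves of arbitrarily large genus with $H^0(X,N_X)=\mathfrak{pgl}_{n+1}$. Hence the rigid curve conjecture of Harris and Morrison holds in $\PP^n$ if and only if $n\leq 3$. The same bound decides the existence of components that are rigid in moduli. The curves are images of curves on an abelian fourfold under a system of even theta functions.
\end{abstract}

\maketitle

\section*{Introduction}

Let $p(t)=dt+1-g$, and let $\hilbp$ be the Hilbert scheme of subschemes of $\PP^n_{\CC}$ with Hilbert polynomial $p(t)$. Up to changes of coordinates, it is covered by the marked schemes on truncated strongly stable ideals \cite{BLR}. In \cite{BCLR} these charts are embedded in affine spaces of low dimension, with the aim of applying them to open problems on Hilbert schemes. In this paper we determine how small a component of such a chart can be when its general point is a smooth, connected, non-degenerate curve $X$ of genus $g\geq2$. The component contains an open subset of the orbit of $X$, so its dimension is at least $n^2+2n$. Two questions arise.

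First, can equality hold? The curve $X$ is called \emph{rigid} if its orbit is open in $\hilbp$. Harris and Morrison expected that the rational normal curves are the only rigid curves \cite[1.47]{HM}.

Second, can a component be \emph{rigid in moduli}, that is, can its smooth curves all be isomorphic and of positive genus? A folklore conjecture, recorded in \cite{KKL}, says that it cannot.

We answer both questions for each value of $n$.

\begin{mainthm}
For $n\geq 2$ the following are equivalent:
\begin{enumerate}[(i)]
\item $n\geq4$;
\item $\PP^n$ contains a rigid curve of positive genus;
\item $\PP^n$ contains smooth, connected, non-degenerate curves $X$ of arbitrarily large genus such that $\mathfrak{pgl}_{n+1}\to H^0(X,N_{X/\PP^n})$ is an isomorphism.
\end{enumerate}
\end{mainthm}

The published results on these questions that we know of are non-existence results. Keem, Kim and Lopez \cite{KKL} exclude components rigid in moduli in $\PP^3$, and in $\PP^n$ for certain ranges of $d$ and $g$. Chen \cite{Ch} proves that a curve in $\PP^4$ is not rigid if $g>3d\sqrt d+O(d)$. Since $\chi(N_X)=5d+1-g$, it is not rigid if $g<5d-23$ either.

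Fantechi and Pardini \cite{FP} and Vakil \cite{Va} control the deformations of a curve by placing it on a variety of higher dimension, embedded in a large projective space, which is forced to deform with the curve. We also use an auxiliary variety, an abelian fourfold $A$. But for $n=4$ our map $f\colon A\dashrightarrow\PP^4$ is dominant, and this creates two difficulties. A normal vector field along the image curve, when read on $A$, has poles on the ramification divisor of $f$. Moreover $f$ is far from injective, and a rigid curve cannot be moved into general position.

We deal with both by writing $A=T\times E_4$, with $E_4$ an elliptic curve. We take a curve $C'\subset T$ that moves in a family, and we find a Zariski dense set of members that carry an additional map $h\colon C'\to E_4$. General position is thus available for the surface $C'\times E_4$. Our curves come from the fibre over $0$ of the map $(c,p)\mapsto\ell p-h(c)$, for a large prime $\ell$. The poles are removed by comparing slopes of vector bundles on $E_4$ (Proposition \ref{extension}).

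Two tools are adapted from the literature. The density argument of Proposition \ref{density} is the one used by Colombo and Pirola \cite{CP} for curves with non-simple Jacobian. The use of isogenies and of the Fourier--Mukai transform to make a polarization small, in Lemma \ref{isogeny}, follows Jiang and Pareschi \cite{JP}. Our construction does not give explicit values of $d$ and $g$.

\medskip

In Section \ref{sec:not} we fix notations and prove a vanishing lemma. In Section \ref{sec:theta} we choose $A$ and $f$, and in Section \ref{sec:family} we study the family of curves on $T$. In Section \ref{sec:emb} we construct the curves in $\PP^n$, and in Section \ref{sec:normal} we compute the sections of their normal bundles. Finally, in Section \ref{sec:cons} we prove the Main Theorem and return to marked schemes.

\section{Notations and generalities}\label{sec:not}

We work over $\CC$ and denote tangent sheaves by $\Theta$. For an abelian variety $A$ we put $\widehat A=\mathrm{Pic}^0(A)$. A \emph{coset} is a translate of an abelian subvariety of positive dimension. We let $G=\{\pm1\}$ act on $A$, and we call a $G$-equivariant map \emph{odd}.

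For a line bundle $L$, let $\At(L)$ be the bundle of differential operators of order $\leq1$ on $L$. It is an extension of $\Theta$ by $\cO$. If $L$ is ample on $A$, then $H^0(\At(L))=\CC$ and
\begin{equation}\label{atiyah}
H^1(\At(L))=\ker\big(H^1(\Theta_A)\xrightarrow{\ c_1(L)\ }H^2(\cO_A)\big).
\end{equation}

On a smooth projective curve $C$, we write $\kappa\cdot\omega\in H^1(\cO_C)$ for the product of $\kappa\in H^1(\Theta_C)$ and $\omega\in H^0(K_C)$. If $\kappa$ is viewed as a functional on $H^0(K_C^2)$, then $\kappa\cdot\omega$ is the functional $\omega'\mapsto\kappa(\omega\omega')$. We write $\bar\omega\in H^1(\cO_C)$ for the class of the conjugate form, and $\exp\colon H^1(\cO_C)\to\mathrm{Pic}^0(C)$ for the exponential. For vector bundles on curves, the maximal slope $\mu_{\max}$ is additive on tensor products, and finite pull-back multiplies the minimal slope $\mu_{\min}$ by the degree.

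We will use the following facts.
\begin{enumerate}[(F1)]
\item On an elliptic curve, every vector bundle is a direct sum of semistable ones. Those of positive degree have non-zero sections. Those of degree $0$ are iterated extensions of line bundles of degree $0$, and come from representations of the period lattice \cite{At}.
\item Let $Z$ be a variety mapping to a homogeneous space $O$ of a connected group, and let $W\subset O$ be a subvariety. The preimage in $Z$ of a general translate of $W$ has dimension at most $\dim Z-\mathrm{codim}\,W$ \cite{Kl}.
\item A closed subvariety of an abelian variety that contains no coset has finitely many torsion points \cite{Ra}.
\item Let $(A,L)$ be a very general polarized abelian fourfold of type $(1,1,1,e)$, with $e\geq6$. Then $|L|$ has no base point \cite{DHS}. Moreover $\mathrm{End}(A)=\ZZ$, and every Hodge class is a multiple of a power of $c_1(L)$ \cite[Chapter 17]{BL}.
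\end{enumerate}

\begin{lemma}\label{isogeny}
Let $T$ be an abelian threefold, $\varepsilon\in\mathrm{End}(T)$ and $\varphi_m=m+\varepsilon$. Let $P$ be a smooth projective variety, $\cE$ a bounded complex of vector bundles on $T\times P$, and $\cG$ a vector bundle on $T\times P$. Suppose that $H^i(T,\cE_s\otimes\alpha)=0$ for all $i\leq q$, $s\in P$ and $\alpha\in\widehat T$. Then, for all large $m$,
\[
H^i(T,\varphi_m^*\cE_s\otimes\cG_s)=0\qquad\text{for all } i\leq q \text{ and } s\in P.
\]
\end{lemma}

\begin{proof}
Dualizing a resolution of $\cG^*$, we get an exact sequence $0\to\cG\to\cG^0\to\cG^1\to\cdots$ whose terms $\cG^j$ are direct sums of box products of ample line bundles. Only finitely many terms affect the degrees $i\le q$. So we may assume that $\cG_s=M$ is a fixed ample line bundle.

Let $\Phi$ be the Fourier--Mukai equivalence and let $\varphi=\varphi_m$, which is an isogeny for large $m$. By \cite[Sections 2 and 3]{Mu}, we have $\Phi\varphi_*=\widehat\varphi^*\Phi$ and $\Phi(M^{-1})=W[-3]$. Here $W$ is a vector bundle such that $[k]^*W$ is a sum of copies of an ample line bundle $M'$, for some $k>0$. Therefore
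\[
H^i(\varphi^*\cE_s\otimes M)=\Ext^i(\varphi_*M^{-1},\cE_s)=H^{i+3}(\widehat T,\widehat\varphi^*W^*\otimes\Phi\cE_s).
\]
By the hypothesis, the relative transform of $\cE$ is represented on $\widehat T\times P$ by a bounded complex of vector bundles in degrees $\geq q+1$. So it suffices to show that $H^j(\widehat\varphi^*W^*\otimes K_s)=0$ for $j<3$, for each term $K$ of this complex.

We pull back by $[k]$, which is injective on cohomology, and apply Serre duality. It remains to see that $\widehat\varphi^*M'\otimes[k]^*K_s^*$ has no higher cohomology. Resolve $[k]^*K^*$ on $\widehat T\times P$ by sums of box products of line bundles. The class of $\widehat\varphi^*M'$ is $m^2M'+O(m)$. So, for large $m$ independent of $s$, the first three terms of the resolution become sums of ample line bundles on $\widehat T\times\{s\}$. These have no higher cohomology.
\end{proof}

\section{Even theta functions on an abelian fourfold}\label{sec:theta}

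From now on we fix $n\geq4$.

\begin{definition}
Let $L$ be a $G$-linearized ample line bundle on an abelian fourfold $A$ with Lie algebra $\ft$. Suppose that $U=H^0(L)^G$ has dimension $n+1$. We denote by $A^\circ$ the complement of the base locus of $U$, and by $f\colon A^\circ\to\PP^n$ the associated map. We put
\begin{align*}
\fD&=\{(x,y)\in A^\circ\times A^\circ : f(x)=f(y),\ y\neq\pm x\},\\
\fT&=\{(x,[w])\in A^\circ\times\PP(\ft) : df_x(w)=0\}.
\end{align*}
For non-zero $a\in A$ and $w\in\ft$ we put
\[
Z_a=\{x\in A^\circ : x+a\in A^\circ,\ f(x+a)=f(x)\},\qquad Z'_w=\{x\in A^\circ: df_x(w)=0\}.
\]
Finally, $Y$ is the closure of $\{a\neq0:\dim Z_a\geq1\}$.
\end{definition}

\begin{proposition}\label{theta}
There is such a pair $(A,L)$, where $A=E_1\times\dots\times E_4$ is a product of elliptic curves isogenous to $\CC/\ZZ[\sqrt{-1}]$, with the following properties:
\begin{enumerate}[(i)]
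\item $\dim(A\setminus A^\circ)\leq1$ and $f$ is generically finite;
\item $\dim\fD\leq4$ and $\dim\fT\leq4$;
\item the sets $Z_a$ and $Z'_w$ have dimension $\leq2$, and none of their two-dimensional components lies in a coset different from $A$;
\item no coset is contained in a member of $|L^{n+1}|$, in $Y$, or in the closure of $\fD$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $e=2n+1$ and $\delta=\mathrm{diag}(1,1,1,e)$. For $\tau$ in the Siegel half-space let $A_\tau=\CC^4/(\tau\ZZ^4+\delta\ZZ^4)$. Put $M=\delta^{-1}\ZZ^4$ and identify $M/\ZZ^4$ with $\ZZ/e$. The functions
\[
\theta_j(z)=\sum_{\mu\in M,\ \mu\equiv j}\exp\big(\pi\sqrt{-1}\,({}^t\mu\tau\mu+2\,{}^t\mu z)\big),\qquad j\in\ZZ/e,
\]
form a basis of the sections of a symmetric line bundle $L$ of type $(1,1,1,e)$. The even sections $\theta_j+\theta_{-j}$ span a space $U$ of dimension $n+1$.

We first prove (i)--(iv) for very general $\tau$, using (F4). The classes $L$ and $L^2/2$ are primitive. Hence every member of $|L|$ is integral, and
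\begin{enumerate}
\item[$(*)$] the intersection of two distinct members of $|L|$ has at most two components, counted with multiplicity.
\end{enumerate}

(i) Translation by $(0,0,0,1)$ multiplies $\theta_j$ by $\zeta^j$, where $\zeta$ is a primitive $e$-th root of unity. Since $e$ is odd, $U$ and its translate span $H^0(L)$. So the base locus of $U$ is disjoint from one of its translates. Any two surfaces in $A$ meet, so the base locus has dimension $\leq1$.

Generic finiteness can be checked for a single $\tau$. Choose a basis of $M$ whose elements have classes $1,2,3,4$ in $\ZZ/e$, and let $\mu_1,\dots,\mu_4$ be the corresponding coordinates. Choose $\tau$ imaginary and translate $z$ so that the general term of the series is
\[
\exp\Big(-s\Big[\sum\mu_a(\mu_a-1)+\Big(\sum\mu_a\Big)\Big(\sum\mu_a-1\Big)\Big]\Big)\,w_1^{\mu_1}\cdots w_4^{\mu_4},
\]
where $s>0$ and $w\in(\CC^*)^4$. The bracket is non-negative, and it vanishes only at $0$ and at the four basis vectors. Since $e\geq9$, the functions $\theta_0$ and $\theta_j+\theta_{-j}$, $1\leq j\leq4$, tend to $1,w_1,\dots,w_4$ as $s\to\infty$. So $f$ is generically finite.

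(ii) No prime divisor $D$ is mapped to a point, because the members of $|L|$ are integral. Nor is $D$ mapped to a curve. Indeed, three general points of that curve lie on a pencil of hyperplanes, and the three fibres over them would contradict $(*)$. It follows that $\dim\fD\leq4$, and that the locus where $df$ has rank $\leq 1$ contains no divisor.

If $df$ vanished along a surface, the members of $|U|$ containing that surface would be singular along it, again contradicting $(*)$. So the locus where $df$ has corank $k\geq1$ has dimension at most $5-k$. This gives $\dim\fT\leq4$.

(iii) Suppose that $Z_a$ contains a dense subset of a prime divisor $D$, and let $t_a$ be translation by $a$. Outside a subset of codimension $\geq2$ in $D$, there is an isomorphism $t_a^*L|_D\to L|_D$ that sends $t_a^*s$ to $s$ for all $s\in U$. It extends to a homomorphism on $D$, because $D$ is Cohen--Macaulay. It then extends to $A$, because $D$ is ample and so $H^1(\alpha(-D))=0$ for $\alpha\in\widehat A$.

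We obtain an element $\vartheta$ of the theta group of $L$, lying over $a$, such that $\vartheta s-s$ vanishes on $D$ for all $s\in U$. The sections of $L$ vanishing on $D$ form a space of dimension $\leq1$. So $\vartheta$ has an eigenspace of dimension $\geq n$. But $a$ has odd order $k\geq3$, and conjugation in the theta group multiplies $\vartheta$ by all $k$-th roots of unity. Hence the eigenspaces of $\vartheta$ have dimension at most $e/3<n$, a contradiction.

Suppose that $Z'_w$ contains $D\cap A^\circ$. Then, on $D\cap A^\circ$, the vector $w$ lifts to a section of $\At(L)$, namely the operator that kills $U$. As before, this section extends to $D$ and then to $A$. This contradicts $H^0(\At(L))=\CC$. The last assertion of (iii) holds because $A$ is simple.

(iv) By (ii), $\dim Y\leq3$. Since $A$ is simple, only $\fD$ needs an argument. A coset in its closure would be a component of the form $\{(ax+x_0,bx+y_0):x\in A\}$, with $a,b$ coprime integers. Pulling back a hyperplane gives $a^2=b^2$. So the coset has equation $y=\pm x+c$ with $c\neq0$, which contradicts (iii).

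It remains to specialize. The dimension bounds are constructible conditions on a moduli space with level structure. So is (iv). Indeed, a closed subvariety contains a coset if and only if it contains a germ of a straight line, and this is expressed by the vanishing at a point of all iterated derivatives of its ideal along an invariant vector field.

The surfaces in (iii) have bounded degree, so they form finitely many families. Over a dense open set of the moduli space only dominant families occur. Their members have class proportional to $L^2$, so no non-zero invariant $1$-form vanishes on them.

Thus (i)--(iv) hold for $\tau$ outside a proper closed analytic subset. Such a subset cannot contain all the matrices $\tau=\sqrt{-1}\,S$ with $S$ rational and positive definite. For these matrices, the Smith normal form of $\delta^{-1}S$ exhibits $A_\tau$ as a product of the required kind.
\end{proof}

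We fix such a pair. We put $T=E_1\times E_2\times E_3$, and denote by $\rho\colon A\to T$ and $p\colon A\to E_4$ the projections. Let $dz_j$ be an invariant form on $E_j$, and write $c_1(L)=\sqrt{-1}\sum c_{jk}\,dz_j\wedge d\bar z_k$, with $(c_{jk})$ Hermitian. We may assume that
\begin{equation}\label{herm}
c_{12}c_{23}c_{31}\notin\mathbb R\qquad\text{and}\qquad(c_{14},c_{24},c_{34})\neq0 .
\end{equation}
The second condition holds because $L$ is not a box product, by Proposition \ref{theta}(iv). The first holds after a suitable automorphism of $T$. Indeed, each $\Hom(E_j,E_k)$ is a lattice in $\CC$, so the elementary automorphisms generate a subgroup of $\mathrm{SL}_3(\CC)$ that is dense for the real Zariski topology.

Applying operators to the sections in $U$ gives an exact sequence on $A$,
\begin{equation}\label{Q}
0\to\At(L)\to U^*\otimes L\to Q\to0 .
\end{equation}
On $A^\circ$, the sheaf $Q$ is the cokernel of $df\colon\ft\otimes\cO\to f^*\Theta_{\PP^n}$. We add $n-4$ general sections of $U^*\otimes L$ to the first map of \eqref{Q} and take the determinant. This gives a non-zero section $\sigma_0\in H^0(L^{n+1})$.

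The divisor of $\sigma_0$ contains no translate of $E_4$. Hence \eqref{Q} stays exact on every fibre of $\rho$, and $Q$ is flat over $T$. For $\beta\in\widehat E_4$ we have $R^1\rho_*(Q\otimes p^*\beta)=0$, since $L$ is ample on the fibres. So the sheaves
\[
\cG_\beta=\rho_*(Q\otimes p^*\beta)
\]
are the restrictions of a vector bundle on $T\times\widehat E_4$.

Choose very ample line bundles $F'$ on $T$ and $F''$ on $E_4$ such that $F\otimes L^{-n-1}$ is very ample, where $F=F'\boxtimes F''$. Let $\sigma\in H^0(F)$ be the product of $\sigma_0$ and a general section of $F\otimes L^{-n-1}$. Then $\sigma$ vanishes on no translate of $T$. The adjugate matrix gives maps on $A^\circ$,
\begin{equation}\label{adj}
(\ft\oplus\CC^{n-4})\otimes\cO\longrightarrow f^*\Theta_{\PP^n}\longrightarrow(\ft\oplus\CC^{n-4})\otimes F ,
\end{equation}
whose composition is multiplication by $\sigma$. The first map extends $df$.

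\section{A family of curves on a product of three elliptic curves}\label{sec:family}

Let $\nu\colon T\to(\PP^1)^3$ be the quotient by $\Gamma=\{\pm1\}^3$, a group that contains $G$. Let $\chi_1,\chi_2,\chi_3$ be the coordinate characters of $\Gamma$ and let $\chi=\chi_1\chi_2\chi_3$. In this section $\{i,j,k\}=\{1,2,3\}$.

\begin{definition}
Let $\Lambda\subset(\PP^1)^3$ be a smooth curve of genus $1$ whose projections $u_i$ have degree $4$. Let $R_i$ be the ramification divisor of $u_i$, and let $B_i$ be the pull-back by $u_i$ of the four branch points of $E_i\to\PP^1$. We say that $\Lambda$ is \emph{admissible} if the six divisors $R_i,B_i$ are reduced and pairwise disjoint, and each map $(u_i,u_j)$ is birational onto its image.
\end{definition}

Let $H_i$ be the class of a fibre of $u_i$ and let $H=H_1+H_2+H_3$. The normal bundle $N_\Lambda$ is a quotient of $\bigoplus\cO(2H_i)$, so $h^1(N_\Lambda)=0$ and $h^0(N_\Lambda)=24$. The admissible curves therefore form a smooth open subset $\mathcal H$ of the Hilbert scheme of $(\PP^1)^3$, of dimension $24$. Three general pencils in one linear system of degree $4$, with general coordinates, give an admissible curve with $H_1=H_2=H_3$.

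For $\Lambda\in\mathcal H$ we put $C=\nu^{-1}(\Lambda)$, with projection $t\colon C\to\Lambda$. Let $r_i\in H^0(2H_i)$ and $b_i\in H^0(4H_i)$ be equations of $R_i$ and $B_i$. The curve $C$ is the fibre product of the double covers $t_i\colon C_i\to\Lambda$ given by $y_i^2=b_i$. It is smooth, and $G$ acts freely on it. For line bundles $\alpha_i$ on $C_i$ we have
\begin{equation}\label{tensor}
t_*(\alpha_1\otimes\alpha_2\otimes\alpha_3)=t_{1*}\alpha_1\otimes t_{2*}\alpha_2\otimes t_{3*}\alpha_3 .
\end{equation}
If $\alpha_i$ comes from $\widehat E_i$, then $t_{i*}\alpha_i$ is $\cO\oplus\cO(-2H_i)$ for $\alpha_i=0$, and $\cO(-H_i)^{\oplus2}$ otherwise. Hence $C$ is connected and $\widehat T\to\mathrm{Pic}^0(C)$ is injective. Equivalently, $H_1(C,\ZZ)\to H_1(T,\ZZ)$ is surjective.

Dividing forms by $\omega_\Lambda/(y_1y_2y_3)$, where $\omega_\Lambda$ generates $H^0(K_\Lambda)$, we identify $K_C$ with $t^*\cO(2H)$. Up to scalars, $dz_i=r_iy_jy_k$. The eigenspaces we need are
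\begin{align*}
H^0(K_C)^{\chi}&=H^0(2H), & H^0(K_C)^{\chi_i}&=y_jy_k\,H^0(2H_i),\\
H^0(K_C^2)^\Gamma&=H^0(4H), & H^0(K_C^2)^{\chi_j\chi_k}&=y_jy_k\,H^0(2H+2H_i).
\end{align*}
For a non-zero $v\in H^0(K_C)^\chi$ we put
\[
V=\langle dz_1,dz_2,dz_3,v\rangle,\qquad N_v=\mathrm{coker}(\Theta_C\to V^*\otimes\cO_C).
\]
The sheaf $N_v$ is a vector bundle of rank $3$. If $v$ is the differential of a map $C\to E_4$, then $N_v$ is the normal bundle of the graph of this map in $A$.

\subsection{First order deformations}

\begin{proposition}\label{first}
Let $\Lambda$ be admissible. For $v$ in a dense open subset of $H^0(K_C)^\chi$, in the Euclidean topology, the following hold:
\begin{enumerate}[(i)]
\item if $\kappa\in H^1(\Theta_C)^\Gamma$ and $\kappa\cdot V=0$, then $\kappa=0$;
\item if $\kappa\in H^1(\Theta_C)^G$ and $\kappa\cdot V\subset\overline V$, then $\kappa$ is $\Gamma$-invariant.
\end{enumerate}
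Both conditions are open in $(\Lambda,v)$, and together they imply $H^0(N_v)^G=0$.
\end{proposition}

\begin{proof}
(i) We need $H^0(4H)=vH^0(2H)+\sum r_ib_jb_kH^0(2H_i)$. This is a Zariski open condition on $v$, so one example is enough.

The subsets of $8$ points of $B_i$ lie in at least three linear equivalence classes. So we can choose such subsets $Z_1\subset B_1$ and $Z_2\subset B_2$ with
\[
Z_1\not\sim2H_1,\qquad Z_2\not\sim2H_2,\qquad Z_1+Z_2\not\sim2H_1+2H_2 .
\]
Let $Z_3$ be general in $|2H-Z_1-Z_2|$, so that $Z_3\not\sim2H_3$. Let $v$ have divisor $Z=Z_1+Z_2+Z_3$. The quotient $H^0(4H)/vH^0(2H)$ is the $24$-dimensional space of sections on $Z$.

Suppose that $\sum r_ib_jb_ka_i$ vanishes on $Z$, where $a_i\in H^0(2H_i)$. Restricting to $Z_1$ gives $a_1|_{Z_1}=0$, hence $a_1=0$. In the same way $Z_2$ gives $a_2=0$, and then $Z_3$ gives $a_3=0$. The equality follows by counting dimensions.

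(ii) Since $V$ and $\overline V$ are $\Gamma$-stable, we may assume that $\kappa$ has character $\chi_j\chi_k$, and we must show that $\kappa=0$. Thus $\kappa$ is a functional on $H^0(2H+2H_i)$, a space of dimension $32$. Comparing characters gives
\[
\kappa\cdot dz_j\in\CC\,\overline{dz_k},\quad\kappa\cdot dz_k\in\CC\,\overline{dz_j},\quad\kappa\cdot dz_i\in\CC\,\bar v,\quad\kappa\cdot v\in\CC\,\overline{dz_i}.
\]
The first two conditions say that $\kappa$ vanishes on $b_i(r_jW_k+r_kW_j)$, where $W_j\subset H^0(2H_j)$ and $W_k\subset H^0(2H_k)$ are hyperplanes that do not depend on $v$. This space has dimension $\geq13$, because $R_j\cap R_k=\emptyset$.

So $\kappa\cdot dz_i$ lies in a fixed subspace of dimension $\leq19$ of the $24$-dimensional space $H^1(\cO_C)^\chi$. We take $\bar v$ outside this subspace. Then $\kappa\cdot dz_i=0$. Hence $\kappa(v\,dz_i)=0$, and the fourth condition gives $\kappa\cdot v=0$.

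Now $\kappa$ vanishes on $r_iH^0(2H)$, so it is a functional on the $8$-dimensional space of sections on $R_i$. It kills $vH^0(2H_i)$ and $b_ir_jW_k$, and the latter space has a non-zero restriction to $R_i$. The restriction of $H^0(2H_i)$ to $R_i$ is a hyperplane that contains no coordinate axis. Moreover $H^0(2H)$ surjects onto the sections on $R_i$. So, for general $v$, the two spaces together span the sections on $R_i$, and $\kappa=0$.

Each condition is the injectivity of linear maps that depend continuously on $(\Lambda,v)$, so it is open. Finally, $H^0(N_v)/V^*$ is the space of those $\kappa$ with $\kappa\cdot V=0$, and $G$ acts on $V^*$ by $-1$. This gives the last assertion.
\end{proof}

\subsection{Twists of the normal bundle}

\begin{proposition}\label{twist}
There is a pair $(\Lambda_0,v_0)$ that satisfies (i) and (ii) of Proposition \ref{first} and also:
\begin{enumerate}[(i)]
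\item $H^0(N_{v_0}\otimes\alpha)=0$ for every torsion point $\alpha\in\widehat T$ whose three components are non-zero;
\item $H^0(N_{v_0}\otimes\exp(\bar v_0)\otimes\alpha)=0$ for every $\alpha\in\widehat T$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\Lambda_0$ with $H_1=H_2=H_3$, and consider first the special form $v=r_1b_3=r_1y_3^2$. The subspaces
\[
\langle dz_1\rangle\subset\langle dz_1,v\rangle\subset\langle dz_1,v,dz_2\rangle\subset V
\]
have base divisors with equations $r_1y_2y_3$, $r_1y_3$, $y_3$ and $1$. The kernels of their evaluation maps filter $N_v^*$. The three quotients are the ideal sheaves of the divisors of $y_2$, $r_1$ and $y_3$. Hence $N_v$ is an iterated extension of three copies of $t^*\cO(2H_1)$.

If the three components of $\alpha$ are non-zero, then $t_*\alpha=\cO(-3H_1)^{\oplus8}$ by \eqref{tensor}. So $H^0(N_v\otimes\alpha)=0$. By semicontinuity, (i) holds for very general $v$.

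For (ii), choose two points in each of three of the four fibres that make up $B_i$. They form a divisor $S_i$ of degree $6$. Let $\widetilde S_i$ be its reduced preimage in $C_i$. We claim that
\begin{equation}\label{mumax}
\mu_{\max}\big(t_{i*}\,\alpha_i(\widetilde S_i)\big)\leq0\qquad\text{for all }\alpha_i\in\widehat E_i .
\end{equation}
For $\alpha_i=0$ the bundle is $\cO\oplus\cO(S_i-2H_i)$, and the claim is clear.

For $\alpha_i\neq0$ the bundle is obtained from $\cO(-H_i)\otimes\CC^2$ by a positive elementary transformation at each point of $S_i$. The direction of the transformation is a point of $\PP(\CC^2)$ that depends only on the fibre of $u_i$. The three directions are not all equal. Otherwise, the direct image on $\PP^1$ of $\alpha_i$ twisted by three ramification points would contain $\cO(2)$, and a line bundle of degree $-1$ on $E_i$ would have a section.

A line subbundle corresponds to a map $\Lambda_0\to\PP(\CC^2)$, of some degree $a$. The subbundle has degree $-4-a+c$, where $c$ is the number of points of $S_i$ at which the map takes the prescribed direction. If $a=0$, then $c\leq4$. If $a>0$, then $a\geq2$ and $c\leq6$. So all line subbundles have degree $\leq0$. The bundle itself has degree $-2$, and \eqref{mumax} follows.

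Let $M_0$ be a square root of $\cO(S_1+S_2+S_3)$, of degree $9$, and put
\[
\eta=\cO_C(\widetilde S_1+\widetilde S_2+\widetilde S_3)\otimes t^*M_0^{-1}.
\]
By \eqref{tensor} and \eqref{mumax}, we have $\mu_{\max}(t_*(\eta\otimes\alpha))\leq-9$ for all $\alpha\in\widehat T$. Since $\deg 2H_1=8$, we get $H^0(N_v\otimes\eta\otimes\alpha)=0$ for all $\alpha\in\widehat T$.

The bundle $\eta$ is pulled back from a line bundle of trivial norm on the double cover $C/\ker\chi\to\Lambda_0$. This cover is ramified, so the kernel of the norm is connected \cite{Mum}. Thus $\eta=\exp(w)$ for some $w\in H^1(\cO_C)^\chi$.

Consider the pairs $(v,w)$ such that $N_v\otimes\exp(w)\otimes\alpha$ has a non-zero section for some $\alpha\in\widehat T$. They form a closed analytic subset, because $\widehat T$ is compact, and we have shown that it is a proper subset. It therefore meets the maximal totally real subspace $\{(v,\bar v)\}$ in a nowhere dense set. Baire's theorem now gives $v_0$.
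\end{proof}

\subsection{Members with a map to $E_4$}

\begin{proposition}\label{density}
Suppose that $(\Lambda_0,v_0)$ satisfies Proposition \ref{first}(i). Then, in a neighbourhood of $(\Lambda_0,v_0)$, the pairs $(\Lambda,v)$ with the following property are dense: $v$ is a multiple of $h_0^*dz_4$ for an odd map $h_0\colon C\to E_4$ whose graph induces a surjection $H_1(C,\ZZ)\to H_1(A,\ZZ)$.
\end{proposition}

\begin{proof}
We trivialize $H^1(C,\ZZ)$ near $\Lambda_0$, and consider the map $(\Lambda,v)\mapsto[v]\in H^1(C,\CC)^\chi$. Both sides have dimension $48$.

The Kodaira--Spencer map $H^0(N_\Lambda)\to H^1(\Theta_C)^\Gamma$ is injective, because $T$ has no $\Gamma$-invariant vector field. Its image kills the forms $dz_i$. By Proposition \ref{first}(i), its composition with $\kappa\mapsto\kappa\cdot v_0$ is injective. So our map is a local isomorphism at $(\Lambda_0,v_0)$.

Write $E_4=\CC/(\ZZ+\tau_4\ZZ)$. Let $a_1,a_2\in H^1(C,\ZZ)^\chi$, and let $I$ be the saturation of $H^1(T,\ZZ)+\ZZ a_1+\ZZ a_2$ in $H^1(C,\ZZ)$. It has rank $\leq8$. Modulo every prime, the map
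\[
H^1(C,\ZZ)^\chi\to H^1(C,\ZZ)/I
\]
has rank $\geq40$. By the Smith normal form, there are $w_1,w_2\in H^1(C,\ZZ)^\chi$ whose images are part of a basis of the target.

For every integer $N$, the classes $e_1=Na_1+w_1$ and $e_2=Na_2+w_2$, together with a basis of $H^1(T,\ZZ)$, are then part of a basis of $H^1(C,\ZZ)$. As $a_1,a_2,N$ vary, the real multiples of the classes $e_1+\tau_4e_2$ are dense in $H^1(C,\CC)^\chi$. When such a class is that of a holomorphic form, integration gives a map $h_0\colon C\to E_4$ with the required surjectivity. Since $\chi(-1)=-1$, a translate of $h_0$ is odd.
\end{proof}

\section{Construction and embedding of the curves}\label{sec:emb}

\subsection{General position}

\begin{lemma}\label{genpos}
Let $\varphi$ be an isogeny of $T$. For $\Lambda$ in a dense Zariski open subset of $\mathcal H$, the surface $\Sigma=\varphi^{-1}(C)\times E_4$ has the following properties:
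\begin{enumerate}[(i)]
\item $\Sigma\subset A^\circ$;
\item $\fD\cap(\Sigma\times\Sigma)$ is finite and contains no torsion point of $A\times A$;
\item there are only finitely many $(x,[w])\in\fT$ such that $x\in\Sigma$, $w\in T_x\Sigma$ and $d\rho(w)\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The conditions are constructible. So it suffices to check them for a general translate of any admissible curve under $\PGL_2^3$. We apply (F2) to maps induced by $\nu\varphi\rho$, and we denote by $\varphi_i\colon A\to E_i$ the components of $\varphi\rho$.

Property (i) follows from Proposition \ref{theta}(i). By (F3) and Proposition \ref{theta}(iv), the set $\fD$ has finitely many torsion points, and a general translate of $\Lambda$ avoids their images.

For the finiteness in (ii), note that the orbits of $\PGL_2^3$ on $(\PP^1)^3\times(\PP^1)^3$ are determined by the set of coordinates in which the two points agree. If there are $c\leq2$ such coordinates, the orbit has dimension $6-c$, and $\Lambda\times\Lambda$ meets it in dimension $\leq2-c$. Since $\dim\fD\leq4$, these orbits contribute finitely many points.

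In the diagonal orbit, $\Lambda$ has codimension $2$. So it suffices to prove, for each $\gamma\in\Gamma$, that
\[
\fD_\gamma=\{(x,y)\in\fD:\varphi\rho(y)=\gamma\,\varphi\rho(x)\}
\]
has dimension $\leq2$. Replacing $y$ by $-y$ and renumbering, we may assume that $\gamma=(1,1,\pm1)$. Put $a=y-x$, so that $x\in Z_a$.

If $\gamma=(1,1,1)$, then $a$ lies in a finite union of one-dimensional cosets. This union meets $Y$ in a finite set, by Proposition \ref{theta}(iv). Since $\dim Z_a\leq2$ for all $a\neq0$, and $Z_a$ is finite for $a\notin Y$, we get $\dim\fD_\gamma\leq2$.

If $\gamma=(1,1,-1)$, then $a$ lies in a finite union of two-dimensional cosets, which meets $Y$ in dimension $\leq1$. For fixed $a$, the point $x\in Z_a$ also satisfies $\varphi_3(2x+a)=0$. By Proposition \ref{theta}(iii), such points form a set of dimension $\leq1$, which is finite for $a\notin Y$. Again $\dim\fD_\gamma\leq2$.

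For (iii), consider first the points $x$ at which $\nu$ is \'etale, that is, such that no $\varphi_i(x)$ is $2$-torsion. There the pair $(x,[w])$ maps to the projectivized tangent bundle of $(\PP^1)^3$. The tangent lines of $\Lambda$ form a curve in this bundle. Since the divisors $R_i$ are disjoint, this curve lies in the open orbit, of dimension $5$, except for finitely many points in orbits of dimension $4$. As $\dim\fT\leq4$, we get finitely many pairs.

If $x\in\Sigma$ and $2\varphi_i(x)=0$, then $T_x\Sigma$ is the fixed plane $\Pi_i=\ker(d\varphi_j,d\varphi_k)$. By Proposition \ref{theta}(iii), each $Z'_w$ meets $\{2\varphi_i=0\}$ in dimension $\leq1$. So the pairs $(x,[w])\in\fT$ with $2\varphi_i(x)=0$ and $w\in\Pi_i$ form a set of dimension $\leq2$. Only finitely many of them lie over a general translate of $\Lambda$.
\end{proof}

\subsection{The choice of the surface}

\begin{proposition}\label{choice}
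There are an isogeny $\varphi$ of $T$, a curve $\Lambda$ as in Lemma \ref{genpos}, and a map $h_0\colon C\to E_4$ as in Proposition \ref{density}, with the following properties. Put $v=h_0^*dz_4$, $C'=\varphi^{-1}(C)$ and $N'=\varphi^*N_v$. Let $\lambda\in\Hom(T,E_4)$ be arbitrary, put $h=h_0\varphi+\lambda\colon C'\to E_4$, and let $I_h$ be the ideal of the graph of $h$ in $T\times E_4$. Then:
\begin{enumerate}[(i)]
\item $v$ satisfies (i) and (ii) of Proposition \ref{first}, and $H^0(C',N')^G=0$;
\item \eqref{herm} holds for the matrix of $c_1(L)$ in the basis $\varphi^*dz_1,\varphi^*dz_2,\varphi^*dz_3,dz_4$;
\item $H^0(C',N'\otimes F'\otimes h^*\beta)=0$ for some $\beta\in\widehat E_4$;
\item no non-zero section of $F'$ vanishes on $C'$, and
\[
H^1\big(T\times E_4,I_h\otimes(\cG_\beta\boxtimes\beta')\big)=0\qquad\text{for all }\beta,\beta'\in\widehat E_4 .
\]
\end{enumerate}
\end{proposition}

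\begin{proof}
We start from the pair $(\Lambda_0,v_0)$ of Proposition \ref{twist}. Choose isogenies $\varepsilon_i\colon\widehat E_{i+1}\to\widehat E_i$, with indices modulo $3$. Let $\varphi=m+\varepsilon$ be the endomorphism of $T$ whose dual is
\[
\widehat\varphi(\alpha)_i=m\alpha_i+\varepsilon_i(\alpha_{i+1}),
\]
where $m$ is a large prime. Then (ii) holds by continuity.

Let $\alpha\in\ker\widehat\varphi$ with, say, $\alpha_1=0$. Then $m\alpha_3=0$, $m^2\alpha_2=0$ and $\varepsilon_1(\alpha_2)=0$. Hence $\alpha_2=0$, and in the same way $\alpha_3=0$. So every non-zero element of $\ker\widehat\varphi$ has three non-zero components.

We claim that the following hold at $(\Lambda,v)=(\Lambda_0,v_0)$ when $m$ is large. Here $J$ is the Albanese variety of $C$, with the induced map $J\to T$, and $\varpi\colon J'\to T$ is the base change of this map by $\varphi$, so that $C'\subset J'$.
\begin{enumerate}[(a)]
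\item $H^0(C,N_v\otimes\alpha)=0$ for all non-zero $\alpha\in\ker\widehat\varphi$.
\item $H^0\big(C',\varphi^*(N_v\otimes\exp(\bar v)\otimes\alpha)\otimes F'\big)=0$ for all $\alpha\in\widehat T$.
\item $H^i\big(J',I_{C'/J'}\otimes\alpha\otimes\varpi^*(\cG_\beta\oplus F')\big)=0$ for $i=0,1$, for all $\alpha\in\widehat J$ and $\beta\in\widehat E_4$.
\end{enumerate}
Statement (a) follows from Proposition \ref{twist}(i). Statement (b) follows from Proposition \ref{twist}(ii) and Lemma \ref{isogeny} with $q=0$.

For (c), note that $H^i(J,I_{C/J}\otimes\alpha)=0$ for $i\leq1$ and all $\alpha\in\widehat J$. Indeed, for $\alpha\neq0$ the groups $H^0(C,\alpha)$ and $H^i(J,\alpha)$ vanish, while $H^i(\cO_J)=H^i(\cO_C)$ for $i\leq1$. We apply Lemma \ref{isogeny}, with $q=1$ and $P=\widehat J\times\widehat E_4$, to the derived direct images on $T$ of the sheaves $I_{C/J}\otimes\alpha$.

Now fix $m$. The parameters $\alpha$ and $\beta$ range over compact sets, so (a), (b) and (c) hold on a neighbourhood of $(\Lambda_0,v_0)$. The same is true of the conditions of Proposition \ref{first}. In this neighbourhood we choose a pair that satisfies both Lemma \ref{genpos} and Proposition \ref{density}.

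Since $H^0(C',N')=\bigoplus_{\alpha\in\ker\widehat\varphi}H^0(C,N_v\otimes\alpha)$, statement (a) gives (i). For this pair, $\exp(\bar v)=h_0^*\beta$ for some $\beta\in\widehat E_4$. Moreover $\lambda^*\beta\in\widehat T=\varphi^*\widehat T$. So (b) gives (iii).

The map $h$ extends to $J'$, and $(\varpi,h)\colon J'\to T\times E_4$ has connected fibres, by the surjectivity on $H_1$. So, for any vector bundle on $T\times E_4$, pull-back to $J'$ is bijective on $H^0$ and injective on $H^1$. By (c), for the bundles $\cG_\beta\boxtimes\beta'$ and $F'$, restriction from $J'$ to $C'$ is also bijective on $H^0$ and injective on $H^1$. This gives (iv).
\end{proof}

\subsection{The curves in $\PP^n$}

We fix these data and put $\Sigma=C'\times E_4$. For a prime $\ell$ let
\[
\pi\colon\Sigma\to E_4,\quad\pi(c,p)=\ell p-h(c),\qquad C_\ell=\pi^{-1}(0).
\]
The curve $C_\ell$ is the preimage of the graph of $h_0$ under the isogeny
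\[
\Psi\colon A\to A,\qquad\Psi(x',p)=(\varphi(x'),\ \ell p-\lambda(x')).
\]
It is smooth, and it is connected by the surjectivity on $H_1$. It is \'etale of degree $\ell^2$ over $C'$, and $G$ acts freely on it. Let $\mathcal L\subset\ft\otimes\cO_\Sigma$ be the line bundle of vectors tangent to the fibres of $\pi$.

\begin{proposition}\label{embed}
For a suitable $\lambda$ and all large $\ell$, the map $df$ is injective on every fibre of $\mathcal L$, and $f$ embeds $C_\ell/G$ in $\PP^n$ as a non-degenerate curve $X_\ell$.
\end{proposition}

\begin{proof}
From each pair in the finite set $\fD\cap(\Sigma\times\Sigma)$ we select a member $x=(x',p)$ that is not torsion. For each of the finitely many pairs $(x,[w])$ of Lemma \ref{genpos}(iii) we write $w=(w',w'')$, where $w'\neq0$ is tangent to $C'$. We choose $\lambda$ such that:
\begin{itemize}
\item $h(x')$ is not torsion whenever a selected point $(x',p)$ has $x'$ not torsion;
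\item $dh(w')\neq0$ for all these vectors $w$.
\end{itemize}
Each condition excludes at most one translate of a subgroup of infinite index in $\Hom(T,E_4)$. So the choice is possible.

Let $(x',p)$ be a selected point. If $p$ is not torsion, then $\ell p=h(x')$ holds for at most one $\ell$. If $p$ is torsion, then $x'$ is not, and the equation never holds. So $\fD\cap(C_\ell\times C_\ell)=\emptyset$ for large $\ell$.

Similarly, $w\in\mathcal L$ means that $\ell w''=dh(w')$, which holds for at most one $\ell$. No non-zero vector of $\mathcal L$ is killed by $d\rho$. So, for large $\ell$, the map $df$ is injective on every fibre of $\mathcal L$, and $f$ embeds $C_\ell/G$.

No member of $|L|$ contains $\Sigma$, by Proposition \ref{theta}(iv). So a curve on $\Sigma$ that lies in a member of $|L|$ has degree at most $L^2\cdot\Sigma$. The degree of $C_\ell$ tends to infinity with $\ell$, so $X_\ell$ is non-degenerate.
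\end{proof}

\section{Sections of the normal bundle}\label{sec:normal}

We fix $\lambda$ as in Proposition \ref{embed}. On $\Sigma$ consider the vector bundles
\[
N=(\ft\otimes\cO_\Sigma)/\mathcal L\simeq\rho^*N',\qquad\cN=f^*\Theta_{\PP^n}/df(\mathcal L),\qquad\cF=(N\oplus\cO^{n-4})\otimes F .
\]
The restriction $N|_{C_\ell}$ is the normal bundle of $C_\ell$ in $A$. The restriction $\cN|_{C_\ell}$ is the pull-back of the normal bundle of $X_\ell$, so that
\begin{equation}\label{NX}
H^0(X_\ell,N_{X_\ell/\PP^n})=H^0(C_\ell,\cN)^G .
\end{equation}

By Proposition \ref{choice}(iv), the section $\sigma$ vanishes on no curve of the form $C'\times\{p_0\}$. So $\Delta=\mathrm{div}(\sigma|_\Sigma)$ is a divisor, independent of $\ell$, and $p$ is non-constant on each of its components. The degree of a map from a curve to $E_4$ is a quadratic form in the map. Hence
\begin{equation}\label{growth}
\text{the degree of $\pi=\ell p-h$ on each component of $\Delta$ tends to infinity with $\ell$.}
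\end{equation}
In particular $C_\ell\not\subset\Delta$ for large $\ell$. From \eqref{adj} we obtain inclusions $\cN\subset\cF\subset\cN(\Delta)$. We also obtain an exact sequence
\begin{equation}\label{NNQ}
0\to N\to\cN\to Q|_\Sigma\to0,
\end{equation}
which stays exact on $C_\ell$.

\subsection{Extension from the curve to the fourfold}

\begin{proposition}\label{extension}
Let $\ell$ be large. For every $s\in H^0(C_\ell,\cN)$, the image of $s$ in $H^0(C_\ell,Q)$ is the restriction of an element of $H^0(A,Q)$.
\end{proposition}

\begin{proof}
We first extend $s$ to $\Sigma$ with poles, then remove the poles, and then pass to $A$.

\emph{Step 1: extension with poles.} Consider the vector bundle
\[
\cE=h_*\big((N'\oplus\cO^{n-4})\otimes F'\big)
\]
on $E_4$, which does not depend on $\ell$. Since $\cO$ is a subsheaf of $N'$, Proposition \ref{choice}(iii) gives $H^0(\cE\otimes\beta)=0$ for some $\beta\in\widehat E_4$. By (F1), we have $\cE=\cE_0\oplus\cE_-$, where $\cE_0$ is semistable of degree $0$ and $\mu_{\max}(\cE_-)<0$. By base change, for large $\ell$,
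\[
H^0(C_\ell,\cF)=H^0(E_4,[\ell]^*\cE\otimes F'')=H^0(E_4,[\ell]^*\cE_0\otimes F'').
\]
We view $s$ as an element of this space, and we may assume that $s\neq0$.

Let $\varrho$ be a representation of the period lattice of $E_4$, on a vector space $W$, that defines $\cE_0$. Let $\mathsf B\subset\mathrm{End}(W)$ be the commutative algebra generated by the image of $\varrho$. Let $\cK$ be the flat bundle with fibre $\mathsf B$ on which the lattice acts through multiplication by $\varrho^{-1}$. Let $k\in\cK_0$ be the element $1\in\mathsf B$ of its fibre at $0$.

On $\Sigma$ we have $\ell p=h+\pi$. So the action $\mathsf B\otimes W\to W$ induces a map of flat bundles
\[
\pi^*\cK\otimes p^*[\ell]^*\cE_0\longrightarrow h^*\cE_0 .
\]
On $C_\ell$, its value at $k$ is the natural identification $p^*[\ell]^*\cE_0=h^*\cE_0$. We apply this map to $s$ and compose with $h^*\cE_0\otimes F''\to\cF$. We obtain a homomorphism on $\Sigma$,
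\[
\psi\colon\pi^*\cK\to\cF\subset\cN(\Delta),\qquad\text{with }\ \psi(k)=s\ \text{ on } C_\ell .
\]
We replace $\cK$ by its smallest subbundle of degree $0$ whose fibre at $0$ contains $k$. It is semistable, and its rank is at most $c_0=(\dim W)^2$, a number independent of $\ell$.

\emph{Step 2: there are no poles.} Let $\zeta$ be a local parameter at $0\in E_4$, and extend $k$ to a local section of $\cK$. Let $\cK^+\supset\cK$ be the bundle generated by $\cK$ and $k/\zeta$. We claim that every non-zero quotient bundle of $\cK^+$ has positive degree.

Indeed, the image of $\cK$ in such a quotient has full rank and degree $\geq0$. If the quotient had degree $\leq0$, then $\cK$ would map onto it. The kernel would be a proper subbundle of $\cK$ of degree $0$, and its fibre at $0$ would contain $k=\zeta\cdot(k/\zeta)$. This contradicts the minimality of $\cK$. Hence
\[
\mu_{\min}(\cK^+)\geq1/c_0 .
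\]

Let $\Delta'\leq\Delta$ be the smallest effective divisor such that $\psi$ takes values in $\cN(\Delta')$. Suppose that $\Delta'\neq0$, and let $D$ be the normalization of one of its components. Then $\psi$ induces a non-zero map $\pi^*\cK|_D\to\cN(\Delta')|_D$.

Since $s$ is a section of $\cN|_{C_\ell}$, the section $\psi(k)$ of $\cN(\Delta')$ vanishes on the scheme $C_\ell\cap\Delta'$. So on $D$ it is divisible by $\pi^*\zeta$. Therefore the map extends to a non-zero map $\pi^*\cK^+|_D\to\cN(\Delta')|_D$, and
\[
\deg(\pi|_D)/c_0\leq\mu_{\max}\big(\cN(\Delta')|_D\big).
\]
The right-hand side is bounded independently of $\ell$. Indeed, $\cN$ is globally generated, its determinant $L^{n+1}\otimes\rho^*K_{C'}$ does not depend on $\ell$, and there are finitely many choices for $\Delta'$ and $D$. For large $\ell$ this contradicts \eqref{growth}. So $\psi$ takes values in $\cN$.

\emph{Step 3: extension to $A$.} Composing $\psi$ with $\cN\to Q|_\Sigma$ gives a section $\psi'$ of $Q\otimes\pi^*\cK^*$ on $\Sigma$. We embed $\Sigma$ in $A\times E_4$ by $(c,p)\mapsto(c,p,h(c))$, so that its ideal is the pull-back of $I_h$. We extend $\pi$ to $A\times E_4$ by $\pi(x',p,p')=\ell p-p'$.

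By (F1), the bundle $\pi^*\cK^*$ is an iterated extension of line bundles $\beta\boxtimes\beta'$ with $\beta,\beta'\in\widehat E_4$. Since $Q$ is flat over $T$ and $R^1\rho_*(Q\otimes p^*\beta)=0$, the projection formula gives
\[
H^1\big(A\times E_4,I_\Sigma\otimes Q\otimes(\beta\boxtimes\beta')\big)=H^1\big(T\times E_4,I_h\otimes(\cG_\beta\boxtimes\beta')\big).
\]
This group vanishes by Proposition \ref{choice}(iv). So $\psi'$ extends to an element of
\[
H^0(A\times E_4,Q\otimes\pi^*\cK^*)=H^0(A,Q)\otimes H^0(E_4,\cK^*),
\]
where the equality comes from using $\pi$ as a coordinate in place of $p'$. Evaluating the second factor at $k$ gives the required section of $Q$.
\end{proof}

\subsection{Infinitesimal rigidity}

\begin{theorem}\label{rigid}
For every large prime $\ell$, the map $\mathfrak{pgl}_{n+1}\to H^0(X_\ell,N_{X_\ell/\PP^n})$ is an isomorphism.
\end{theorem}

\begin{proof}
The map is injective, because $X_\ell$ is irreducible, non-degenerate and of genus $\geq2$. By \eqref{NX}, we must show that every $s\in H^0(C_\ell,\cN)^G$ comes from a vector field on $\PP^n$.

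By Proposition \ref{extension} and averaging, the image of $s$ in $Q$ is the restriction of some $q\in H^0(A,Q)^G$. Let $\xi\in H^1(\At(L))\subset H^1(\Theta_A)$ be the coboundary of $q$ in \eqref{Q}. We first show that $\xi=0$.

Since $q|_{C_\ell}$ lifts to $\cN$, sequence \eqref{NNQ} shows that $\xi$ maps to zero in $H^1(C_\ell,N)$. So $\xi|_{C_\ell}$ comes from a class in $H^1(\Theta_{C_\ell})$. The groups $\ker\Psi$ and $G$ fix $\xi$, so we may average this class over them. We obtain $\kappa\in H^1(\Theta_C)^G$ with the following property. If we identify $H^0(\Omega_A)$ with $V$ and $H^1(\cO_A)$ with $\overline V$ by means of $\Psi$, then $\xi$ is the map $\omega\mapsto\kappa\cdot\omega$.

In particular $\kappa\cdot V\subset\overline V$. By Proposition \ref{first}(ii), the class $\kappa$ is $\Gamma$-invariant. The forms $dz_1,dz_2,dz_3,v$ have distinct characters. Therefore $\xi(\omega_j)=\xi_j\bar\omega_j$ for some $\xi_j\in\CC$, where
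\[
\omega_j=\varphi^*dz_j\quad(j\leq3),\qquad\omega_4=dz_4-\ell^{-1}\lambda^*dz_4 .
\]
Let $(c_{jk})$ be the matrix of $c_1(L)$ in this basis. As $\ell\to\infty$, it tends to the matrix of Proposition \ref{choice}(ii). So it satisfies \eqref{herm} for large $\ell$.

By \eqref{atiyah} we have $\sum c_{jk}\xi_j\,\bar\omega_j\wedge\bar\omega_k=0$, that is,
\[
\xi_jc_{jk}=\xi_k\overline{c_{jk}}\qquad\text{for all } j\neq k .
\]
The relations for $(j,k)=(1,2),(2,3),(3,1)$ give $\xi_1\,c_{12}c_{23}c_{31}=\xi_1\,\overline{c_{12}c_{23}c_{31}}$. Hence $\xi_1=0$, and then $\xi_2=\xi_3=0$. Since some $c_{j4}$ with $j\leq3$ is non-zero, also $\xi_4=0$.

Thus $q$ comes from $H^0(U^*\otimes L)^G=U^*\otimes U$. After subtracting a vector field on $\PP^n$, we may assume that $s\in H^0(C_\ell,N)^G$. Now
\[
H^0(C_\ell,N)=\bigoplus_{\beta\in\widehat E_4,\ \ell\beta=0}H^0(C',N'\otimes h^*\beta).
\]
By Proposition \ref{choice}(iii) and semicontinuity, only finitely many $\beta\in\widehat E_4$ have $H^0(C',N'\otimes h^*\beta)\neq0$. So, for a large prime $\ell$, only $\beta=0$ contributes. Then $s\in H^0(C',N')^G$, which is zero by Proposition \ref{choice}(i).
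\end{proof}

\section{Consequences for Hilbert schemes and marked schemes}\label{sec:cons}

\begin{proof}[Proof of the Main Theorem]
Assume (i). The curve $X_\ell$ has genus $1+\ell^2(g(C')-1)/2$, where $g(C')\geq2$. So (iii) follows from Proposition \ref{embed} and Theorem \ref{rigid}.

Assume (iii). The orbit of $X$ has the same dimension as the tangent space $H^0(N_X)$. So the Hilbert scheme is smooth at $X$ and the orbit is open. This gives (ii).

Finally, we check that (ii) fails for $n\leq3$. Plane curves of degree $d\geq3$ depend on at least $9>\dim\PGL_3$ parameters. A smooth curve of positive genus that spans $\PP^3$ has degree $d\geq4$. It lies on a component of dimension at least $\chi(N_X)=4d>15=\dim\PGL_4$.
\end{proof}

\begin{corollary}
Let $n\geq3$. The Hilbert scheme of smooth non-degenerate curves in $\PP^n$ has a component of positive genus that is rigid in moduli if and only if $n\geq4$.
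\end{corollary}

\begin{proof}
For $n\geq4$, take the closure of the orbit of $X_\ell$. The case $n=3$ is the main result of \cite{KKL}.
\end{proof}

\begin{corollary}
For every $n\geq4$ there are infinitely many saturated strongly stable ideals $\underline J\subset\CC[x_0,\dots,x_n]$ with the following property. For all large $m$, the marked scheme $\Mf(\underline J_{\geq m})$ has a generically smooth component of dimension $n^2+2n$ whose general point is a smooth non-degenerate curve of genus $\geq2$. No component with such a general point has smaller dimension.
\end{corollary}

\begin{proof}
Let $p(t)$ be the Hilbert polynomial of $X_\ell$, and let $r$ be its Gotzmann number. By \cite{BLR}, after a change of coordinates $X_\ell$ lies in an open subscheme of $\hilbp$ of the form $\Mf(\underline J_{\geq r})$. By \cite[Theorem 5.7]{BCLR}, the schemes $\Mf(\underline J_{\geq m})$ with $m\geq r$ are all isomorphic. The orbit of $X_\ell$ gives the required component, and different values of $\ell$ give different Hilbert polynomials. The last assertion holds because a smooth non-degenerate curve of genus $\geq2$ has finite stabilizer in $\PGL_{n+1}$.
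\end{proof}

\begin{thebibliography}{BCLR}

\bibitem[At]{At} M.~F. Atiyah, \emph{Vector bundles over an elliptic curve}, Proc. London Math. Soc. (3) \textbf{7} (1957), 414--452.

\bibitem[BCLR]{BCLR} C. Bertone, F. Cioffi, P. Lella, M. Roggero, \emph{Upgraded methods for the effective computation of marked schemes on a strongly stable ideal}, J. Symbolic Comput. \textbf{50} (2013), 263--290.

\bibitem[BLR]{BLR} C. Bertone, P. Lella, M. Roggero, \emph{A Borel open cover of the Hilbert scheme}, J. Symbolic Comput. \textbf{53} (2013), 119--135.

\bibitem[BL]{BL} C. Birkenhake, H. Lange, \emph{Complex abelian varieties}, 2nd ed., Springer, 2004.

\bibitem[Ch]{Ch} D. Chen, \emph{On the dimension of the Hilbert scheme of curves}, arXiv:0808.3604.

\bibitem[CP]{CP} E. Colombo, G.~P. Pirola, \emph{Some density results for curves with non simple Jacobians}, Math. Ann. \textbf{288} (1990), 161--178.

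\bibitem[DHS]{DHS} O. Debarre, K. Hulek, J. Spandaw, \emph{Very ample linear systems on abelian varieties}, Math. Ann. \textbf{300} (1994), 181--202.

\bibitem[FP]{FP} B. Fantechi, R. Pardini, \emph{On the Hilbert scheme of curves in higher-dimensional projective space}, arXiv:alg-geom/9501009.

\bibitem[HM]{HM} J. Harris, I. Morrison, \emph{Moduli of curves}, Graduate Texts in Mathematics 187, Springer, 1998.

\bibitem[JP]{JP} Z. Jiang, G. Pareschi, \emph{Cohomological rank functions on abelian varieties}, arXiv:1707.05888.

\bibitem[KKL]{KKL} C. Keem, Y.-H. Kim, A.~F. Lopez, \emph{Irreducibility and components rigid in moduli of the Hilbert scheme of smooth curves}, Math. Z. \textbf{292} (2019), 1207--1222.

\bibitem[Kl]{Kl} S.~L. Kleiman, \emph{The transversality of a general translate}, Compositio Math. \textbf{28} (1974), 287--297.

\bibitem[Mu]{Mu} S. Mukai, \emph{Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves}, Nagoya Math. J. \textbf{81} (1981), 153--175.

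\bibitem[Mum]{Mum} D. Mumford, \emph{Prym varieties I}, in: Contributions to analysis, Academic Press, 1974, 325--350.

\bibitem[Ra]{Ra} M. Raynaud, \emph{Sous-vari\'et\'es d'une vari\'et\'e ab\'elienne et points de torsion}, in: Arithmetic and geometry I, Progr. Math. 35, Birkh\"auser, 1983, 327--352.

\bibitem[Va]{Va} R. Vakil, \emph{Murphy's law in algebraic geometry: badly-behaved deformation spaces}, Invent. Math. \textbf{164} (2006), 569--590.

\end{thebibliography}

\end{document}
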